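\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\epsilon}

\title{Sharp Risk Bounds for the Log-Concave Maximum Likelihood Estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case squared Hellinger risk of the log-concave maximum likelihood estimator (MLE) up to absolute constants, for every dimension $d\ge2$ and sample size $n>d$. First, for $d\ge3$ the risk is $\Theta(\min\{1,d\,n^{-2/(d+1)}\})$. This removes the logarithmic factor from the known bounds and identifies their dimensional constant. Second, in the plane a logarithmic factor is unavoidable: the minimax rate is $\Theta(n^{-2/3}(\log n)^{1/3})$, and the MLE attains it. Hence the MLE is minimax rate optimal in every fixed dimension. Finally, its dependence on the dimension is not optimal: for $d\geq3$ and $n\ge(Cd)^{(d+1)/2}$, another estimator has risk at most $C\log(d)\,n^{-2/(d+1)}$.
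\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_n$ be independent samples from an unknown density $f_0$ in the class $\Fcal_d$ of upper semicontinuous log-concave densities on $\R^d$. For $n>d$, the maximum likelihood estimator
\[
\widehat f=\operatorname*{argmax}_{f\in\Fcal_d}\sum_{i=1}^n\log f(X_i)
\]
almost surely exists and is unique. It is affine equivariant and is supported on the convex hull of the sample \cite{CSS}. For $d\ge2$, the best known bounds on its squared Hellinger risk are
\begin{equation}\label{eq:known}
c\,n^{-\frac2{d+1}}\le\sup_{f_0\in\Fcal_d}\E h^2(\widehat f,f_0)\le C(d)\,n^{-\frac2{d+1}}\log n .
\end{equation}
The upper bound is due to Kim and Samworth \cite{KS} for $d=2,3$, and to Kur, Dagan and Rakhlin \cite{KDR} for $d\ge4$. The lower bound holds for every estimator. Two questions remain: whether the logarithm is needed, and how the risk depends on $d$. This paper answers both.

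For $d\ge4$ we reduce the problem, as in \cite{KDR}, to an empirical process indexed by level sets. Truncating the likelihood ratio makes the contributions of the levels summable, and an affine invariant chaining gives the sharp constant. For $d=2,3$ the level sets alone lose too much. There we cover the support of $f_0$ by cells on which $\log f_0$ is nearly affine, and we show that each cell contributes essentially a constant to the log-likelihood ratio. The problem then becomes one of counting cells.

\section{Main Results}

We write $h^2(f,g)=\frac12\int(\sqrt f-\sqrt g)^2$ and $\Rcal_{h^2}(\bar f,\Fcal_d)=\sup_{f_0\in\Fcal_d}\E h^2(\bar f,f_0)$. The distribution with density $f_0$ is $\PP$, the empirical measure is $\PP_n$, and $\nu_n=\PP_n-\PP$. The volume of a set $A$ is $|A|$, and $\Kcal_d$ is the collection of convex sets in $\R^d$. The letters $c,C,C_0,\dots$ denote positive \emph{absolute} constants; $c$ and $C$ may change between occurrences.

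\begin{theorem}\label{thm:main}
For all $d\ge3$ and $n>d$,
\[
c\min\big\{1,\,d\,n^{-\frac2{d+1}}\big\}\le\Rcal_{h^2}(\widehat f,\Fcal_d)\le C\min\big\{1,\,d\,n^{-\frac2{d+1}}\big\}.
\]
\end{theorem}

In the plane, neither side of \eqref{eq:known} has the right order.

\begin{theorem}\label{thm:plane}
For $d=2$ and all $n\ge3$,
\[
c\,n^{-\frac23}(\log n)^{\frac13}\le\inf_{\bar f}\Rcal_{h^2}(\bar f,\Fcal_2)\le\Rcal_{h^2}(\widehat f,\Fcal_2)\le C\,n^{-\frac23}(\log n)^{\frac13}.
\]
\end{theorem}

Together with \eqref{eq:known} and the case $d=1$ in \cite{KS}, these theorems show that the MLE is minimax rate optimal in each fixed dimension. The next result shows that the factor $d$ in Theorem~\ref{thm:main} is a defect of the MLE.

\begin{theorem}\label{thm:minimax}
For all $d\ge3$ and $n\ge(Cd)^{(d+1)/2}$,
\[
\inf_{\bar f}\Rcal_{h^2}(\bar f,\Fcal_d)\le C\log(d)\,n^{-\frac2{d+1}}.
\]
\end{theorem}

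\begin{remark}
By Theorem~\ref{thm:main}, this range of $n$ contains every sample size at which the risk of the MLE is below a small absolute constant. Throughout the range, the MLE is suboptimal by a factor of at least $cd/\log d$, and the minimax lower bound of \cite{KDR} is sharp up to a factor $C\log d$.
\end{remark}

For $d\ge4$, Theorem~\ref{thm:main} rests on the following lemma, proved in Section~\ref{sec:key}.

\begin{lemma}\label{lem:key}
Let $d\ge4$. Let $A$ be a measurable set with $f_0\le\rho$ on $A$ and $\PP(A)\le v$, and put $\eps=C_0(nv)^{-2/(d+1)}$, where $C_0$ is a large absolute constant. Then, with suprema over $K\in\Kcal_d$ such that $\rho|K|\le v$,
\begin{align}
\E\sup_K|\nu_n(K\cap A)|&\le Cd\,n^{-\frac2{d+1}}v^{\frac{d-1}{d+1}},\label{eq:key1}\\
\E\sup_K\big(|\nu_n(K\cap A)|-4d\eps\rho|K|\big)_+&\le\eps v\qquad\text{if }\eps\le1/d.\label{eq:key2}
\end{align}
\end{lemma}

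It also yields a bound conjectured in \cite{KDR}.

\begin{corollary}\label{cor:convex}
For $d\ge4$ and every $f_0\in\Fcal_d$, $\ \E\sup_{K\in\Kcal_d}|\PP_n(K)-\PP(K)|\le Cd\,n^{-2/(d+1)}$.
\end{corollary}

\section{Prior Work}

\paragraph{Density estimation in Hellinger distance.}
Kim and Samworth \cite{KS} proved the lower bound in \eqref{eq:known} with a constant depending on $d$, and \cite{KDR} made the constant absolute. The reduction to convex level sets comes from \cite{SD,CDSS}. Combined with chaining, it gave the upper bound of \cite{KDR}, whose authors expected the logarithm to be removable for $d\ge4$. Han \cite{Han} obtained the same rate, also up to logarithms, for $s$-concave densities. Faster rates for special $f_0$ are proved in \cite{FGKS}. The survey \cite{Sam} records the logarithmic gap for every $d\ge2$. Truncation of the likelihood ratio is a classical device \cite{WS}.

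\paragraph{Convex bodies and entropy.}
For uniform densities on convex bodies, the convex hull attains the rate $n^{-2/(d+1)}$; see \cite{Bru}. The entropy of convex sets and functions was studied by Bronshtein \cite{Bro} and by Gao and Wellner \cite{GW}, who showed that the boundary of the domain can dominate it. Our cells are Macbeath regions, used as in the theory of cap coverings \cite{BL}. Both the covering theorem behind our dimensional constants and the idea of counting cells by pairing them with polar cells come from Arya, da Fonseca and Mount \cite{AFM}.

\paragraph{Smoothing by diffusions.}
Theorem~\ref{thm:minimax} uses the diffusion associated with moment measures \cite{CK,Kla,Kol,Fat}. Smoothing a function and then truncating its spectrum is familiar from the learning of convex sets under the Gaussian measure \cite{KOS}.

\section{Discussion: the logarithm and the dimension}

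The following heuristic, which is not used in the proofs, explains the planar rate. Take $f_0\propto(1-\|x\|^2)^a$ on the disc. The annulus at distance about $s$ from the boundary consists of $s^{-1/2}$ cells, each holding $ns^{3/2}$ points. On each cell $\log f_0$ has curvature $a$, so the cell carries $(a^2ns^{3/2})^{1/3}$ estimable parameters. Thus every dyadic annulus carries $(a^2n)^{1/3}$ parameters. The density stays bounded below on about $\min\{1/a,\log n\}$ relevant annuli, so the total is largest, of order $(n\log n)^{1/3}$, when $a=1/\log n$. For $d\ge3$ the outermost scale dominates the corresponding sum.

We do not determine the dimensional constant of the \emph{minimax} risk. It remains open whether the factor $\log d$ in Theorem~\ref{thm:minimax} is needed, and whether that theorem holds for smaller $n$.

\section{Preliminaries and notations}

The Euclidean unit ball is $B$, and $B(x,r)=x+rB$. For a centrally symmetric body $Q$, we write $Q^{(\lambda)}$ for its dilate by $\lambda$ about its center. Expectations of suprema are outer expectations.

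\subsection{Geometry}

Let $\Kcal^*$ be the set of convex bodies with centroid $0$ and $B\subset K\subset dB$. Every convex body is an affine image of a member of $\Kcal^*$ \cite{KLS}.

\begin{lemma}[\cite{AFM}]\label{lem:afm}
Let $K\subset\R^d$ be a convex body with centroid $0$, and let $0<\eps\le1$. Then $K$ is covered by at most $C^d\eps^{-(d-1)/2}$ centrally symmetric convex bodies $Q$ with $Q^{(2)}\subset(1+\eps)K$.
\end{lemma}

Covering each $Q$ by $163^d$ translates of $Q^{(1/81)}$ centered in $Q$, we may replace $Q^{(2)}$ by $Q^{(81)}$ in this lemma. We also use the standard fact that, if a cube is cut into $q^d$ equal cubes, the boundary of a convex set meets $O_d(q^{d-1})$ of them.

\subsection{Likelihood}

If $x_0$ is a mode of $f\in\Fcal_d$, then $f(\frac{x+x_0}2)\ge\sqrt{\|f\|_\infty f(x)}$. Integrating gives $\int\sqrt f\le2^d\|f\|_\infty^{-1/2}$. Hence, for $\theta>0$,
\begin{equation}\label{eq:tail}
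\max\Big\{\theta\,|\{f\ge\theta\}|,\ \int_{\{f\le\theta\}}f\Big\}\le\min\big\{1,\ 2^d\sqrt{\theta/\|f\|_\infty}\big\}.
\end{equation}
In the upper bounds for the MLE we rescale so that $\|f_0\|_\infty=1$.

On $\{f_0>0\}$ define $u_f=\max\{\log(f/f_0),-2\}$. Since $\max\{\log r,-2\}\le2(\sqrt r-1)$, we have $\PP u_f\le-2h^2(f,f_0)$. Since $\PP_nu_{\widehat f}\ge\PP_n\log(\widehat f/f_0)\ge0$, it follows that
\begin{equation}\label{eq:basic}
2h^2(\widehat f,f_0)\le\nu_n(u_{\widehat f}).
\end{equation}

\begin{lemma}\label{lem:good}
For $d\ge2$, the event $\Gcal=\{e^{-3d}\le\|\widehat f\|_\infty\le4e^{3d}\}$ satisfies
\[
\Pr(\Gcal^c)\le e^{-n}+\Pr\Big(\sup_{K\in\Kcal_d}\nu_n(K)\ge1/4\Big).
\]
\end{lemma}

\begin{proof}
Let $M=\|\widehat f\|_\infty$. Comparing the likelihood of $\widehat f$ with that of $\widehat f^{1/2}/\int\widehat f^{1/2}$ gives $\PP_n\log(M/\widehat f)\le2d\log2$. So $K=\{\widehat f\ge Me^{-3d}\}$ has $\PP_n(K)\ge1/2$, while $\PP(K)\le|K|\le e^{3d}/M$. Thus $M>4e^{3d}$ implies $\nu_n(K)\ge1/4$. Next, $\log M\ge\PP_n\log f_0$, so $M<e^{-3d}$ implies $\prod_if_0(X_i)^{-1/2}>e^{3dn/2}$. By Markov's inequality, this has probability at most $2^{dn}e^{-3dn/2}\le e^{-n}$.
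\end{proof}

\section{Proof of Theorem \ref{thm:main}, Upper Bound for $d\ge4$}

Put $\eps=C_0(e^2n)^{-2/(d+1)}$. Since $h^2\le1$, we may assume $\eps\le1/d$. By Lemma~\ref{lem:good}, Corollary~\ref{cor:convex} and Markov's inequality, $\Pr(\Gcal^c)\le Cd\eps$.

Let $K_t=\{\widehat f\ge e^t\}$ and $A_t=\{0<f_0\le e^{t+2}\}$. Then $u_{\widehat f}+2=\int_\R1_{K_t\cap A_t}\,dt$ on $\{f_0>0\}$. On $\Gcal$, the set $K_t$ is empty for $t>3d+2$, so \eqref{eq:basic} gives
\[
2h^2(\widehat f,f_0)\le\int_{-\infty}^{3d+2}\nu_n(K_t\cap A_t)\,dt .
\]
Put $\rho_t=e^{t+2}$ and $v_t=e^2\min\{1,e^{3d+t/2}\}$. By \eqref{eq:tail}, $\PP(A_t)\le v_t$, and $\rho_t|K_t|\le v_t$ on $\Gcal$. So Lemma~\ref{lem:key} applies at each level. We use \eqref{eq:key2} for $t\ge-6d$, where $v_t=e^2$, and \eqref{eq:key1} for $t<-6d$. Since $\int\rho_t|K_t|\,dt=e^2\int\widehat f=e^2$, we obtain
\[
2\E\big[h^2(\widehat f,f_0)1_\Gcal\big]\le4e^2d\eps+(9d+2)e^2\eps+Cd\,n^{-\frac2{d+1}}\int_{-\infty}^{-6d}v_t^{\frac{d-1}{d+1}}dt\le Cd\,n^{-\frac2{d+1}}.\tag*{\qed}
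\]

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}

We first bound the entropy of convex bodies with respect to dilation.

\begin{lemma}\label{lem:entropy}
For $d\ge2$ and $0<\eps\le1$, the set $\Kcal^*$ can be partitioned into at most $\exp(C^d\eps^{-(d-1)/2})$ classes such that $K\subset e^\eps K'$ whenever $K,K'$ lie in the same class.
\end{lemma}

\begin{proof}
Suppose first that $\eps=1$. For $K\in\Kcal^*$ we have $|K\cap-K|\ge2^{-d}|K|$ \cite{MP}. By volume comparison, $K$ is covered by $C^d$ translates of $\frac18(K\cap-K)$ centered in $K$. Round the centers to a fixed $\frac18$-net of $dB$, and let $W$ be the convex hull of the rounded points. Then $W\subset\frac98K$ and $K\subset W+\frac14K$, so $\frac34K\subset W$. There are at most $\exp(C^d)$ possible $W$, and two bodies with the same $W$ satisfy $K\subset\frac32K'$.

Now take a class at scale $\eps$ and a member $K_0$. Cover $e^\eps K_0$ by bodies $Q$ as in Lemma~\ref{lem:afm}, with $Q^{(81)}\subset e^{2\eps}K_0$. Split the class according to which of these bodies $K$ meets. This gives at most $\exp(C^d\eps^{-(d-1)/2})$ subclasses. Let $K,K'$ be in one subclass and $x\in K$. Some $Q$ contains both $x$ and a point $x'\in K'$. Then $z=x'+40(x-x')\in Q^{(81)}\subset e^{3\eps}K'$, and
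\[
x=\tfrac{39}{40}x'+\tfrac1{40}z\in\big(1+\tfrac1{40}(e^{3\eps}-1)\big)K'\subset e^{\eps/2}K'.
\]
So the subclasses are at scale $\eps/2$. Iterate, and sum the geometric series.
\end{proof}

We now prove Lemma~\ref{lem:key}. If $\eps>1/d$, the left side of \eqref{eq:key1} is at most $2\PP(A)\le2d\eps v$. Otherwise \eqref{eq:key1} follows from \eqref{eq:key2}. So assume $\eps\le1/d$, and put $m=nv$. Then $m\ge C_0^{(d+1)/2}$ and $m\eps\ge m^{3/5}$.

Let $\eps_k=2^{-k}$, and choose $r$ with $\eps/2<\eps_r\le\eps$. By Lemma~\ref{lem:entropy}, there is a family of at most $\exp(C^d\eps_k^{-(d-1)/2})$ polytopes such that each $K^*\in\Kcal^*$ satisfies $K^*\subset W_k\subset e^{\eps_k}K^*$ for some member $W_k$. Taking nets in the polar bodies, we can arrange that each polytope has at most $(Cd/\eps_k)^d$ facets. Write each convex body as $K=T(K^*)$ with $T$ affine, and set $\pi_k(K)=T(W_k)$ and $\pi_{-1}(K)=\emptyset$.

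Let $\mathcal S_k$ consist of the sets $A\cap(\pi_k(K)\setminus\pi_{k-1}(K))$ and $A\cap(\pi_{k-1}(K)\setminus\pi_k(K))$, where $\rho|K|\le v$. Each has probability at most $C^d\eps_kv$. For fixed $W_k$ and $W_{k-1}$, the trace of such a set on the sample is determined by the signs of at most $2N(Cd/\eps_k)^d$ affine functions of $T^{-1}\in\R^{d(d+1)}$, where $N=n\PP_n(A)$. Recall that $p$ affine functions on $\R^D$ have at most $(2p+1)^D$ sign patterns. Let $H_k$ be the logarithm of twice the number of traces of $\mathcal S_k$. Since $\E N\le m$, Jensen's inequality gives
\[
\E H_k\le C^d\big(\eps_k^{-(d-1)/2}+\log m\big).
\]
Put $Z_k=\E\sup_{S\in\mathcal S_k}|\nu_n(S)|$. Symmetrization, the maximal inequality for finitely many Rademacher sums, and Cauchy--Schwarz give $Z_k\le C\sqrt{\E H_k\,(C^d\eps_kv+Z_k)/n}$. Hence $nZ_k\le C^d(\sqrt{m\eps_k\E H_k}+\E H_k)$. Since $d\ge4$,
\[
n\sum_{k=0}^rZ_k\le C^d\Big(\sqrt m\,\eps^{-\frac{d-3}4}+\eps^{-\frac{d-1}2}+\sqrt{m\log m}+\log^2m\Big)\le C^dC_0^{-\frac{d+1}{40}}\,m\eps .
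\]
In the last step we used $m\eps^{(d+1)/2}=C_0^{(d+1)/2}$ for the first two terms, and bounded the other two by $Cm^{11/20}$. For large $C_0$, telescoping yields
\begin{equation}\label{eq:chain}
\E\sup_{\rho|K|\le v}|\nu_n(\pi_r(K)\cap A)|\le\eps v/2 .
\end{equation}

Let $K$ be convex with nonempty interior and $\rho|K|\le v$. Dilating about its centroid, set $K^+=\pi_r(\overline K)$ and $K^-=\pi_r(e^{-2\eps_r}\overline K)$. Then $K^-\subset K\subset K^+$ and $|K^+\setminus K^-|\le(e^{d\eps}-e^{-2d\eps})|K|\le4d\eps|K|$. Therefore
\[
|\nu_n(K\cap A)|\le\max_\pm|\nu_n(K^\pm\cap A)|+4d\eps\rho|K|.
\]
Almost surely, convex sets with empty interior contain at most $d\le m\eps/2$ sample points. Together with \eqref{eq:chain}, this proves \eqref{eq:key2}.\qed

\section{Proof of Corollary \ref{cor:convex}}

Assume $\|f_0\|_\infty=1$. For $j\ge0$, let $A_j=\{e^{-j-1}<f_0\le e^{-j}\}$, $D_j=\{f_0\ge e^{-j-1}\}$ and $v_j=e^{-j}|D_j|$. Since $K\cap A_j=(K\cap D_j)\cap A_j$, applying \eqref{eq:key1} with $\rho=e^{-j}$ gives
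\[
\E\sup_{K\in\Kcal_d}|\nu_n(K)|\le Cd\,n^{-\frac2{d+1}}\sum_jv_j^{\frac{d-1}{d+1}}.
\]
We have $\sum_jv_j\le5\int f_0=5$. By H\"older's inequality, the terms with $j<2d$ sum to at most $5(2d)^{2/(d+1)}\le C$. The remaining terms sum to at most $C$, because $v_j\le2e^{-(j-2d)/2}$ by \eqref{eq:tail}.\qed

\section{Proof of Theorem \ref{thm:main}, Lower Bound}

Let $f_0$ be uniform on $B$, and let $s=\frac18n^{-2/(d+1)}$. A cap of height $s$ has probability at most $\sqrt d\,s(2s)^{(d-1)/2}\le1/(2n)$. So each $x\in B$ with $\|x\|>1-s$ lies outside the convex hull of the sample with probability at least $1/2$. Since $\widehat f$ vanishes outside the hull,
\[
\E h^2(\widehat f,f_0)\ge\tfrac14\big(1-(1-s)^d\big)\ge c\min\{1,ds\}.\tag*{\qed}
\]

\section{Proof of Theorems \ref{thm:main} and \ref{thm:plane}, Upper Bound for $d=2,3$}

In this section $d\in\{2,3\}$. The proof uses two lemmas, which are proved below.

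\begin{lemma}\label{lem:cover}
Let $D$ be a convex body, let $\psi:D\to\R$ be convex and lower semicontinuous with $\sup\psi-\inf\psi\le5$, and let $L\ge0$ be an integer. There are centrally symmetric convex bodies $Q_1,\dots,Q_N$, affine functions $\ell_i$ and numbers $\beta_i\le1$ such that:
\begin{enumerate}
\item $Q_i^{(4)}\subset D$, $|\psi-\ell_i|\le\beta_i$ on $Q_i^{(2)}$, and no point lies in more than $C$ of the $Q_i^{(2)}$;
\item $|D\setminus\bigcup_iQ_i|+\sum_i\beta_i^2|Q_i|\le C2^{-L}|D|$;
\item $N\le C\sqrt{(L+1)2^L}$ if $d=2$, and $N\le C2^L$ if $d=3$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:local}
Let $j\ge0$, and let $Q$ be a centrally symmetric convex body. Suppose that $|\log f_0+j|\le2$ and $|\log f_0-\ell|\le\beta\le1$ on $Q^{(2)}$, where $\ell$ is affine. Put $m=ne^{-j}|Q|$. For measurable $A\subset Q$ and $\kappa>0$,
\[
\E\sup_{f\in\Fcal_d,\ f\le4e^9}\Big\{n\nu_n(u_f1_A)-\kappa n\int_{Q^{(2)}}(\sqrt f-\sqrt{f_0})^2\Big\}\le C_\kappa\big((1+j)^5+m\beta^2\big).
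\]
\end{lemma}

Let $\Psi(m)=(m\log m)^{1/3}$ if $d=2$, and $\Psi(m)=m^{1/2}$ if $d=3$. We must show that $n\E h^2(\widehat f,f_0)\le C\Psi(n)$.

By \eqref{eq:tail} and John's theorem, some parallelepiped $R$ of volume at most $C$ has $\PP(R^c)\le1/50$. Cut it into $q^d$ congruent pieces $I$. Every convex $K$ satisfies $\nu_n(K)\le\PP_n(R^c)+\sum_I|\nu_n(I)|+C/q$. Taking $q$ to be a large constant, Chebyshev's inequality and Lemma~\ref{lem:good} give $\Pr(\Gcal^c)\le C/n$.

For $j\ge0$, put $S_j=\{e^{-j-1}<f_0\le e^{-j}\}$, $D_j=\{f_0\ge e^{-j-2}\}$ and $m_j=ne^{-j/2}$. By \eqref{eq:tail}, $ne^{-j}|D_j|\le Cm_j$. If $m_j\ge3$, apply Lemma~\ref{lem:cover} to $\max\{-\log f_0,j-3\}$ on $D_j$, with $2^L\asymp m_j/\Psi(m_j)$, and keep only the cells $Q_{ji}$ that meet $S_j$. If $m_j<3$, take no cells. Let $N_j$ be the number of cells and $W_j=S_j\setminus\bigcup_iQ_{ji}$. In both cases,
\begin{equation}\label{eq:level}
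N_j+ne^{-j}\sum_i\beta_{ji}^2|Q_{ji}|+n\PP(W_j)\le Ce^{-j/6}\Psi(n).
\end{equation}

If $x\in Q_{ji}\cap S_j$ and $z\in Q_{ji}^{(2)}$, then $2x-z\in Q_{ji}^{(4)}\subset D_j$. By convexity, $-\log f_0(z)\ge2j-(j+2)$. Thus $|\log f_0+j|\le2$ on $Q_{ji}^{(2)}$, and Lemma~\ref{lem:local} applies to every cell. It also follows that no point lies in more than $C_1$ of the $Q_{ji}^{(2)}$, over all $j$ and $i$.

Partition $S_j\setminus W_j$ into sets $A_{ji}\subset Q_{ji}$. Let $Z_{ji}$ be the supremum in Lemma~\ref{lem:local} for $A_{ji}$, with $\kappa=1/(2C_1)$. On $\Gcal$ we have $|u_{\widehat f}|\le C(1+j)$ on $S_j$, so \eqref{eq:basic} gives
\[
2nh^2(\widehat f,f_0)\le nh^2(\widehat f,f_0)+\sum_{j,i}Z_{ji}+C\sum_j(1+j)\,n(\PP_n+\PP)(W_j).
\]
Each $Z_{ji}$ is nonnegative, as the choice $f=f_0$ shows. Taking expectations and using \eqref{eq:level},
\[
n\E\big[h^2(\widehat f,f_0)1_\Gcal\big]\le C\sum_j(1+j)^5e^{-j/6}\Psi(n)\le C\Psi(n).\tag*{\qed}
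\]

\subsection{Proof of Lemma \ref{lem:cover}}

By John's theorem, assume $D\subset B$ and $|D|\ge c$. Set $\psi=+\infty$ outside $D$. For $x$ in the interior of $D$, fix a subgradient $p_x$ and put $\psi_x(z)=\psi(z)-\psi(x)-\ip{p_x}{z-x}\ge0$. Define the symmetric convex body
\[
M_\alpha(x)=\{w:\ \psi(x+w)+\psi(x-w)-2\psi(x)\le\alpha\}.
\]
Then $\psi_x\le\alpha$ on $x+M_\alpha(x)$. If $z\in x+\frac12M_\alpha(x)$, the second difference of $\psi$ at $z$ is therefore at most $2\alpha$ on $\frac12M_\alpha(x)$, and so $\frac14M_\alpha(x)\subset M_\alpha(z)$. Applying this twice,
\begin{equation}\label{eq:mac}
z\in x+\tfrac18M_\alpha(x)\quad\Longrightarrow\quad\tfrac14M_\alpha(x)\subset M_\alpha(z)\subset4M_\alpha(x).
\end{equation}

\paragraph{Classes of slopes.}
For $k\ge0$, put $\alpha_k=2^{(k-L)/2}$, $r_k=2^{-k}\alpha_k$, and
\[
U_k=\{x\in D:\ \psi\le\psi(x)+\alpha_k\text{ on }B(x,r_k)\}.
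\]
Put $U_k=\emptyset$ for $k<0$. These sets increase with $k$. We claim that
\begin{equation}\label{eq:budget}
\sum_{k=0}^L2^k|D\setminus U_k|\le C .
\end{equation}
If $x\in D\setminus U_k$, then by convexity $\psi(x+2r_ke)>\psi(x)+\alpha_k$ for some signed coordinate vector $e$. On a line with direction $e$, the restriction of $\psi$ is a convex function $g$ on an interval. Either $x$ is within $2r_k$ of the end of the interval, or $g'>2^{k-1}$ at $x+2r_ke$. Since $\sum_{k\le L}2^kr_k\le C$ and $\sum_k2^k|\{g'>2^{k-1}\}|\le4\int g'_+\le20$, Fubini's theorem gives \eqref{eq:budget}.

Next, let $x\in U_j$ with $j\le k$, and let $z\in x+\frac12M_{\alpha_k}(x)$. Then $\|p_x\|\le\alpha_j/r_j$, so $\psi_x\le2\alpha_j$ on $B(x,r_j)$. Each point of $B(z,r_j/2)$ is the midpoint of a point of $B(x,r_j)$ and a point of $x+M_{\alpha_k}(x)$. Hence
\begin{equation}\label{eq:stable}
\psi\le\psi(z)+2\alpha_k\quad\text{on }B(z,r_j/2).
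\end{equation}
We deduce that
\begin{equation}\label{eq:class}
x\in U_k\setminus U_{k-1}\quad\Longrightarrow\quad x+\tfrac18M_{\alpha_k}(x)\subset U_{k+2}\setminus U_{k-7}.
\end{equation}
Indeed, \eqref{eq:stable} with $j=k$ gives the inclusion in $U_{k+2}$. Suppose a point $z$ of this set lay in $U_{k-7}$. By \eqref{eq:mac}, we could apply \eqref{eq:stable} with $x$ and $z$ exchanged. By convexity, we would get $\psi\le\psi(x)+\alpha_k/2$ on the ball of radius $r_{k-7}/8=r_{k-1}$ about $x$. This contradicts $x\notin U_{k-1}$.

\paragraph{The cells.}
Let $\eta=1/272$. For each $0\le k\le L$, choose a maximal family $(x_i)_{i\in I_k}$ in $U_k\setminus U_{k-1}$ such that the sets $x_i+\eta M_i$ are disjoint, where $M_i=M_{\alpha_k}(x_i)$. The family is finite because $M_i\supset B(0,r_k/2)$. Put $Q_i=x_i+\frac1{16}M_i$, $\ell_i=\psi-\psi_{x_i}$ and $\beta_i=\alpha_k$.

If $x\in U_k\setminus U_{k-1}$, then $x+\eta M_{\alpha_k}(x)$ meets $x_i+\eta M_i$ for some $i\in I_k$. By \eqref{eq:mac}, $M_{\alpha_k}(x)\subset16M_i$, so $x\in Q_i$. Thus the cells cover $U_L$.

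If $z\in Q_i^{(2)}$ with $i\in I_k$, then by \eqref{eq:mac} the set $x_i+\eta M_i$ lies in $z+M_{\alpha_k}(z)$ and fills a constant fraction of it. So this happens for at most $C$ indices in $I_k$, and by \eqref{eq:class} for at most $C$ values of $k$. This proves the first assertion.

Let $a_k=2^k|D\setminus U_{k-7}|$. By \eqref{eq:budget} and \eqref{eq:class},
\begin{equation}\label{eq:primal}
\sum_{k=0}^La_k\le C,\qquad\sum_{i\in I_k}|M_i|\le C2^{-k}a_k .
\end{equation}
Since $\alpha_k^2=2^{k-L}$ and $|D\setminus U_L|\le C2^{-L}$, the second assertion follows.

\paragraph{Counting.}
Fix $k$ and write $\alpha=\alpha_k$. For $i\in I_k$, let
\[
P_i=\{y:\ \psi(z)\ge\psi(x_i)+\ip y{z-x_i}-\alpha\text{ for all }z\}.
\]
Since $x_i\in U_k$, we have $P_i\subset2^{k+1}B$. By \cite[\S23]{Roc}, the support function of $P_i-p_{x_i}$ at $w$ is $\inf_{s>0}(\psi_{x_i}(x_i+sw)+\alpha)/s\ge0$. If $w\notin M_i$, one of the numbers $\psi_{x_i}(x_i\pm w)$ exceeds $\alpha/2$, so the support function is at least $\alpha/2$ at $w$ or at $-w$. Hence $P_i-P_i\supset\frac\alpha2M_i^\circ$, where $M_i^\circ$ is the polar body. By John's theorem, $P_i\supset y_i+\frac\alpha{12}M_i^\circ$ for some $y_i$, and $Y_i=y_i+\frac\alpha{24}M_i^\circ$ has volume at least $c\alpha^d/|M_i|$.

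The sets $Y_i$ have bounded overlap. To see this, fix $y$, let $g$ be $\psi-\ip y\cdot$ minus its infimum, and let $\Sigma=\{g\le3\alpha\}$. Suppose $y\in Y_i$. Then $g(x_i)\le\alpha$, so $x_i+M_i\subset\Sigma$. Moreover, for $z\in\Sigma$ and $w\in\frac\alpha{24}M_i^\circ$, the relation $y+w\in P_i$ gives $\ip w{z-x_i}\le4\alpha$. So $\Sigma\subset x_i+96M_i$. Each of the corresponding disjoint sets $x_i+\eta M_i$ therefore fills a constant fraction of $\Sigma$.

It follows that $\sum_{i\in I_k}|M_i|^{-1}\le C(2^k/\alpha_k)^d=C2^{d(k+L)/2}$. By \eqref{eq:primal} and Cauchy--Schwarz,
\[
\#I_k\le C\big(a_k\,2^{-k}\,2^{d(k+L)/2}\big)^{1/2}.
\]
For $d=2$ this is $C\sqrt{a_k2^L}$, and $\sum_k\sqrt{a_k}\le C\sqrt{L+1}$. For $d=3$ it is at most $C2^{(k+3L)/4}$, which sums to at most $C2^L$.\qed

\subsection{Proof of Lemma \ref{lem:local}}

Choose affine coordinates in which $Q=-Q$ and $B\subset Q\subset2B$. Put $g=\log f-\ell$, and let $\delta^2$ be the average of $(e^{g/2}-1)^2$ over $2Q$. The penalty in the lemma is at least $c\kappa m\delta^2-C\kappa m\beta^2$. We treat two cases.

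\paragraph{The case $\delta\le1/1200$.}
By Chebyshev's inequality, $|g|\le400\delta$ on a set $F\subset2Q$ that misses at most a fraction $10^{-4}$ of $2Q$. Every $x\in\frac74Q$ is then the midpoint of two points of $F\cap(x+\frac14Q)$, so $g\ge-400\delta$ on $\frac74Q$. For $x\in\frac32Q$, pick $z\in F\cap(x+\frac18Q)$. Then $g(x)\le2g(z)-g(2z-x)\le1200\delta$. In particular, $u_f=g+(\ell-\log f_0)$ on $Q$.

Let $\mathcal H$ be the class of concave functions on $\frac32Q$ bounded by $1$. They are $4$-Lipschitz on $Q$, so their $\eta$-entropy in the uniform norm on $Q$ is at most $C\eta^{-d/2}$ \cite{Bro}. The entropy integral converges because $d\le3$. By \cite[Theorem 2.14.1]{vdVW} with envelope $1_A$, the variable $Z=\sup_{\chi\in\mathcal H}|n\nu_n(\chi1_A)|$ satisfies $\E Z^2\le Cn\PP(A)\le Cm$. Also, $W=n\nu_n((\ell-\log f_0)1_A)$ satisfies $\E|W|\le C\sqrt m\,\beta\le C(1+m\beta^2)$. The expression inside the supremum is at most
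\[
1200\delta Z-c\kappa m\delta^2+|W|+C\kappa m\beta^2\le\frac{CZ^2}{\kappa m}+|W|+C\kappa m\beta^2 .
\]
The right side does not depend on $f$, and its mean is at most $C_\kappa(1+m\beta^2)$.

\paragraph{The case $\delta>1/1200$.}
On $Q$ we have $u_f=\max\{\phi-\log f_0,-2\}$, where $\phi=\max\{\log f,-j-4\}$. The functions $u_f$, $\phi$ and $\log f_0$ are bounded on $Q$ by $b=C(1+j)$, and the last two have convex superlevel sets. Cut $[-2,2]^d$ into $q^d$ equal cubes $I$. Integrating over levels, the oscillations of $u_f$ on the sets $I\cap Q$ sum to at most $Cbq^{d-1}$. Since $n\PP(A\cap I)\le Cmq^{-d}$,
\[
n\nu_n(u_f1_A)\le bT+Cbm/q,\qquad T=\sum_I|n\nu_n(A\cap I)|,\qquad\E T^2\le Cq^dm .
\]
Take $q=\lceil C_\kappa b\rceil$, large enough that the penalty absorbs $Cbm/q$. The expression inside the supremum is then at most
\[
bT-c\kappa m+C\kappa m\beta^2\le\frac{Cb^2T^2}{\kappa m}+C\kappa m\beta^2,
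\]
whose mean is at most $C_\kappa(b^5+m\beta^2)$. Adding the bounds from the two cases proves the lemma.\qed

\section{Proof of Theorem \ref{thm:plane}, Lower Bound}

The minimax risk is nonincreasing in $n$, so we may assume that $n$ is large. Let $a=1/\log n$, let $\psi=-a\log(1-\|x\|^2)$ on the open unit disc, and let $f_*\propto e^{-\psi}$. For each $s=8^{-k}\ge n^{-1/3}$ with $k\ge1$, consider the rectangle
\[
R_s=[1-2s,1-s]\times[-\sqrt s/2,\sqrt s/2].
\]
On it, $s\le1-\|x\|^2\le4s$, and hence $f_*\asymp1$. We can choose at least $cs^{-1/2}$ disjoint rotated copies of $R_s$. Copies belonging to different $s$ are disjoint.

For $x\in R_s$ and $w\in\R^2$ we have $w_1^2\le8\ip xw^2+2sw_2^2$. Therefore
\[
\ip{\nabla^2\psi(x)w}w\ge\frac{a\|w\|^2}{2s}+\frac{a\ip xw^2}{4s^2}\ge\frac a{32}\Big(\frac{w_1^2}{s^2}+\frac{w_2^2}s\Big).
\]
Cut each copy into a $q_s\times q_s$ grid of cells, where $q_s=\lfloor(na^2s^{3/2})^{1/6}\rfloor\ge1$. In coordinates that make a cell the unit square, $\nabla^2\psi\succeq\frac a{32}q_s^{-2}I$. The total number of cells is
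\[
N\ge c\sum_ss^{-1/2}q_s^2\ge c(na^2)^{1/3}\log n=c(n\log n)^{1/3}.
\]

Fix nonzero smooth functions $\chi_1,\chi_2\ge0$ with disjoint compact supports in the open unit square and Hessians of norm at most $1$. Fix a small constant $\gamma\le1/32$. On the $i$th cell, in the above coordinates, put
\[
g_i=\gamma aq_s^{-2}\big(t_i\chi_1-(1-t_i)\chi_2\big).
\]
By the intermediate value theorem, we can choose $t_i\in[0,1]$ so that $\int f_*(e^{g_i}-1)=0$. For every $\sigma\in\{0,1\}^N$, the function $f_\sigma=f_*\exp(\sum_i\sigma_ig_i)$ is then a log-concave density. A cell has area $s^{3/2}q_s^{-2}$, so changing one coordinate of $\sigma$ contributes $\Theta(\gamma^2a^2s^{3/2}q_s^{-6})=\Theta(\gamma^2/n)$ to $h^2$. These contributions add over the cells. For small $\gamma$, Assouad's lemma \cite{Tsy} gives a minimax risk of at least $cN/n$.\qed

\section{Proof of Theorem \ref{thm:minimax}}

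By Theorem~\ref{thm:main}, we may assume $d\ge6$. We use the following entropy bound, which is proved in the next two subsections.

\begin{lemma}\label{lem:bodies}
Let $0<\eps\le1/d$ and $R\ge d$. The convex bodies in $RB$ that contain a ball of radius $1/R$ can be partitioned into at most $\exp\big((C/\eps)^{(d-1)/2}+Cd^2\log(R/\eps)\big)$ classes, within each of which $|K\triangle K'|\le C\eps\log(d)\,|K|$.
\end{lemma}

Let $\Fcal'$ be the set of $f\in\Fcal_d$ with mean in $B$ and covariance between $I/2$ and $2I$. We claim that, for $\eps\le1/d$, it is covered by $\exp((C/\eps)^{(d-1)/2})$ Hellinger balls of squared radius $C\eps\log d$.

Write $f=Me^{-\psi}$ with $M=\|f\|_\infty$, and let $K_t=\{\psi\le t\}$. Put $t_*=\lceil2d+2\log(1/\eps)\rceil$, and choose an integer $J$ with $\sqrt\eps/2<2^{-J}\le\sqrt\eps$. The set $\mathcal T=2^{-J}\mathbb Z\cap(0,t_*]$ has at most $Cd/\eps$ elements. For $t\in\mathcal T$, let $j(t)$ be the least $j\ge0$ with $2^jt\in\mathbb Z$, and set
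\[
\eps_t=\min\big\{1/d,\ \eps\,2^{j(t)/2}e^{(t-2d)_+/4}\big\}.
\]
By \cite[Theorem 5.14]{LV}, $M\ge e^{-Cd}$, and $\psi\le Cd$ on a ball of radius $c$ about the mean. By convexity and the bound $|K_t|\le e^t/M$, each $K_t$ with $t\in\mathcal T$ satisfies the hypothesis of Lemma~\ref{lem:bodies} with $\log R=C(d\log d+\log(1/\eps))$. Record the class of $K_t$ at scale $\eps_t$, and let $\widetilde K_t$ be a fixed representative of that class. Since $d\ge6$, the logarithm of the number of possible records is at most
\[
\Big(\frac C\eps\Big)^{\frac{d-1}2}Cd\sum_{j\ge0}2^{j-j(d-1)/4}+\frac{Cd}\eps\Big((Cd)^{\frac{d-1}2}+Cd^2\log\frac R\eps\Big)\le\Big(\frac C\eps\Big)^{\frac{d-1}2}.
\]

Define $\widetilde\psi(x)$ as follows. Find the least integer $k\in\mathcal T$ with $x\in\widetilde K_k$, and put $\widetilde\psi(x)=\infty$ if there is none. Otherwise bisect $[k-1,k]$ a total of $J$ times, keeping the lower half exactly when $x\in\widetilde K_t$ for the current midpoint $t$. Let $\widetilde\psi(x)$ be the final right endpoint, and put $\widetilde f=Me^{-\widetilde\psi}$.

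Compare this search with the same search for the true sets $K_t$. If they first disagree at level $t$, then $x\in K_t\triangle\widetilde K_t$ and $(\sqrt f-\widetilde f^{1/2})^2(x)\le C4^{-j(t)}Me^{-t}$. If they never disagree, then either $|\psi-\widetilde\psi|(x)\le\sqrt\eps$, or $\widetilde f(x)=0$ and $x\notin K_{t_*}$. The latter region has mass at most $\eps$ by \eqref{eq:tail}. With $w(t)=Me^{-t}|K_t|$, we get
\[
\int(\sqrt f-\widetilde f^{1/2})^2\le C\eps+C\log(d)\sum_{t\in\mathcal T}4^{-j(t)}\eps_tw(t).
\]
Now $\int_0^\infty w=1$, and $w(t)\le e\,w(t')$ for $t\le t'\le t+1$. Also $w(t)\le e^{-(t-2d)/2}$ by \eqref{eq:tail}. So the terms with $j(t)=j$ sum to at most $C\eps2^{-j/2}$, and the integral is at most $C\eps\log d$. The normalized function $\widetilde f/\int\widetilde f$ depends only on the record, which proves the claim.

Standardize the second half of the sample by the empirical mean and covariance of the first half. By Chebyshev's inequality, the standardized density lies in $\Fcal'$ except with probability $Cd^2/n$. For any $N$ given densities $f_i$, there is an estimator with risk at most $C(\min_ih^2(f_i,f_0)+(1+\log N)/n)$ \cite{Bir}. Apply it to the above cover with $\eps=Cn^{-2/(d+1)}$, which is at most $1/d$ by the assumption on $n$. Undoing the standardization gives an estimator with risk at most $C\eps\log d$.\qed

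\subsection{Entropy near a convex potential}

\begin{lemma}\label{lem:smooth}
Let $m\ge2$ and $0<\eps\le1/m$. Let $\mu\propto e^{-V_0}$ be a probability measure on $\R^m$, with $V_0$ convex and Lipschitz. The convex functions $V$ with $|V-V_0|\le16m\eps$ are covered by $\exp((C/\eps)^{m/2})$ balls of radius $C\eps\log m$ in $L_1(\mu)$.
\end{lemma}

\begin{proof}
All these $V$ share the Lipschitz constant of $V_0$. Mollify them at scale $r$ and add $r\|x\|^2$. As $r\to0$, the differences $v=V-V_0$ converge uniformly over the class, and the measures converge in total variation. So we may assume that $V$ and $V_0$ are smooth with bounded Hessians, and that $V_0$ is uniformly convex. We also center $\mu$.

There is a convex function $\varphi$ such that $e^{-\varphi}$ is a centered density that $\nabla\varphi$ pushes forward to $\mu$ \cite{CK}. Its Hessian is bounded (\cite{Kla}; see \cite[Corollary 2.4]{Fat}), and by Monge--Amp\`ere regularity $\nabla\varphi$ is a smooth diffeomorphism of $\R^m$. Let $\varphi^*$ be its Legendre transform. The bounded matrix field $\tau=(\nabla^2\varphi^*)^{-1}$ is a Stein kernel \cite[Theorem 2.3]{Fat}, so that
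\[
\int\ip\tau{\nabla^2V}\,d\mu=\int\ip x{\nabla V}\,d\mu .
\]
The operator $\Lcal=\ip\tau{\nabla^2}-\ip x\nabla$ is the weighted Laplacian of the complete manifold $(\R^m,\nabla^2\varphi^*,\mu)$. Its Bakry--\'Emery curvature is nonnegative \cite{Kol}. Hence Wang's Harnack inequality \cite{Wang} holds, with the Riemannian distance:
\begin{equation}\label{eq:harnack}
(e^{\eps\Lcal}w)^2(x)\le e^{\eps\Lcal}(w^2)(x')\,\exp\big(\operatorname{dist}(x,x')^2/(2\eps)\big).
\end{equation}

\emph{Step 1: $\|\Lcal v\|_1\le Cm$.} Since $\mu$ is centered, $V_0(0)\le\min V_0+m$ \cite{Fra}. So $\ip x{\nabla V}\ge V(x)-V(0)\ge-Cm$ for every $V$ in the class. Integration by parts gives
\[
\int\ip x{\nabla V_0}\,d\mu=m,\qquad\int\ip x{\nabla v}\,d\mu=\int v\,\big(\ip x{\nabla V_0}-m\big)\,d\mu .
\]
As $|v|\le16$, it follows that $\int|\ip x{\nabla V}|\,d\mu\le Cm$, first for $V=V_0$ and then for all $V$. Since $\ip\tau{\nabla^2V}\ge0$, the Stein identity yields $\|\Lcal V\|_1\le Cm$, and the claim follows.

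\emph{Step 2: a Hilbert--Schmidt bound.} Let $X\sim\mu$ and $Y=\nabla\varphi^*(X)\sim e^{-\varphi}$. Then $\E XY^\top=I$. Their differential entropies satisfy
\[
H(Y)=m-\E\varphi^*(X),\qquad H(X)\le\E\varphi^*(X)+\log\int e^{-\varphi^*}.
\]
The functional Santal\'o inequality \cite{Leh} states that $\int e^{-\varphi^*}\le(2\pi)^m$, so $H(X)+H(Y)\le Cm$. The slicing theorem \cite{KL} gives $H(Z)\ge\frac12\log\det\operatorname{Cov}Z-Cm$ for log-concave $Z$. Choose a matrix $A$ such that $AX$ and $A^{-\top}Y$ have the same covariance $\Sigma$. Then $\det\Sigma\le C^m$. Also $\Sigma\succeq I$, because $\operatorname{Cov}(AX-A^{-\top}Y)=2\Sigma-2I$.

Put $z(x)=Ax+A^{-\top}\nabla\varphi^*(x)$. By Cauchy--Schwarz along the straight segment,
\[
\operatorname{dist}(x,x')^2\le\ip{x-x'}{\nabla\varphi^*(x)-\nabla\varphi^*(x')}\le\tfrac14\|z(x)-z(x')\|^2 .
\]
Paouris' inequality \cite{Pao} states that an isotropic log-concave $Z$ satisfies $\Pr(\|Z\|\ge Ct\sqrt m)\le e^{-t\sqrt m}$ for $t\ge1$. So $S=\{x:z(x)\in C\sqrt m\,\Sigma^{1/2}B\}$ has $\mu(S^c)\le m^{-2}$. Covering this ellipsoid by balls of radius $\sqrt{m\eps}$ partitions $S$ into $N\le(C/\eps)^{m/2}$ sets $S_i$ of Riemannian diameter at most $\sqrt{m\eps}$. Averaging \eqref{eq:harnack} over $x'\in S_i$ gives $(e^{\eps\Lcal}w)^2\le e^{m/2}\|w\|_2^2/\mu(S_i)$ on $S_i$. Therefore
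\[
\|1_Se^{\eps\Lcal}\|_{HS}^2\le e^{m/2}N .
\]

\emph{Step 3: truncation.} Let $t=\eps\log(m)/m$, and let $\Pi$ be the spectral projection of $-\Lcal$ onto $[0,m/\eps]$. Step 1 and the bound $\|v\|_2\le16m\eps$ give
\[
\|v-e^{t\Lcal}v\|_1\le C\eps\log m,\qquad\|e^{t\Lcal}(I-\Pi)v\|_2\le16\eps,\qquad\|1_{S^c}e^{t\Lcal}\Pi v\|_1\le16\eps .
\]
The remaining part, $1_Se^{t\Lcal}\Pi v$, equals $1_Se^{\eps\Lcal}w$ for some $w$ with $\|w\|_2\le16me^m\eps$. By Sudakov's inequality, the image of the unit ball under a Hilbert--Schmidt operator $T$ has $\eta$-entropy at most $C\|T\|_{HS}^2/\eta^2$. So these remaining parts have $\eps$-entropy at most $Cm^2e^{5m/2}N\le(C/\eps)^{m/2}$ in $L_2(\mu)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:bodies}}

Write $K=T(K^*)$ with $K^*\in\Kcal^*$. The entries of the affine map $T$ are at most $R$ in absolute value, and the inverse of its linear part has norm at most $dR$. Record these entries to accuracy $\eps/(d^5R)$, which leaves $\exp(Cd^2\log(R/\eps))$ possibilities. Two maps with the same record satisfy $T'(K^*)\subset T((1+\eps/d)K^*)$ and the reverse inclusion. The two images therefore differ in relative volume by at most $C\eps$. So it suffices to treat $K\in\Kcal^*$.

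By Lemma~\ref{lem:entropy}, we may restrict to a class in which $K_0\subset K\subset e^{2\eps}K_0$, for a fixed body $K_0$ with $e^{-1}B\subset K_0\subset dB$. Let $g,g',g_0$ be the gauges of $K,K',K_0$, and let $Z=\int e^{-g_0}$. In polar coordinates, using $d\eps\le1$,
\begin{equation}\label{eq:gauge}
|K\triangle K'|\le C\,\frac{|K_0|}Z\int|g-g'|e^{-g_0}.
\end{equation}
The function $V=\max\{g,g_0-8d\eps\}$ is convex and lies between $g_0-8d\eps$ and $g_0$. Also
\begin{equation}\label{eq:trunc}
0\le V-g\le2\eps(g_0-4d)_+\le4\eps e^{-2d}e^{g_0/2}.
\end{equation}

For $s\in\Gamma=\{\pm e^{i/d}:i\in\mathbb Z\}$ and $F\ge0$, put $I_s(F)=\frac{|s|}d\int_{\R^{d-1}}F(y,s)\,dy$. Suppose that $F(\lambda x)\le\lambda F(x)$ for $\lambda\ge1$. This holds for $|g-g'|e^{-g_0}$, for $e^{-g_0}$ and for $e^{-g_0/2}$. By scaling, the integral of $F$ over the slab where $x_d$ lies between $s$ and $e^{1/d}s$ is at most $CI_s(F)$. In turn, $I_s(F)$ is at most $C$ times the integral over the slab between $e^{-1/d}s$ and $s$. Using \eqref{eq:trunc} and $\int e^{-g_0/2}=2^dZ$, we obtain
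\begin{equation}\label{eq:slices}
\int|g-g'|e^{-g_0}\le C\sum_{s\in\Gamma}I_s\big(|V-V'|e^{-g_0}\big)+C\eps Z,\qquad\sum_{s\in\Gamma}I_s(e^{-g_0})\le CZ .
\end{equation}

Under the density $e^{-g_0}/Z$, we have $\E|x_d|\le d\,\E g_0=d^2$. The marginal density of $x_d$ is at most $e$, because $g_0$ is $e$-Lipschitz. So the slices with $|s|\notin[1/d,d^3]$ have total weight $\sum I_s(e^{-g_0})\le CZ/d$, and they contribute at most $C\eps Z$ to \eqref{eq:slices}.

On each of the other slices, of which there are at most $Cd\log d$, apply Lemma~\ref{lem:smooth} with $m=d-1$ and $V_0=g_0(\cdot,s)$. Record a ball that contains $V(\cdot,s)$. There are at most $\exp((C/\eps)^{(d-1)/2})$ possible records in total. If $K$ and $K'$ have the same record, then $I_s(|V-V'|e^{-g_0})\le C\eps\log(d)\,I_s(e^{-g_0})$ on each of these slices. The lemma follows from \eqref{eq:gauge} and \eqref{eq:slices}.\qed

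\end{document}
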